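# Sharp eigenfunction and Strichartz estimates on compact simple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compact simple Lie group of dimension $d$ and rank $r\ge2$. For every $p\geq 2$ we determine the optimal exponent in the $L^p$ bound for Laplace eigenfunctions on $G$, and in the $L^p$ Strichartz estimate. The critical exponents are $2n/(n-2)$ and $2(n+2)/n$, where $n=(d+r)/2$. The main tool is a transference inequality from a maximal torus to $G$.

## 1. Introduction

Let $G$ be a compact connected Lie group with simple Lie algebra and a bi-invariant metric, of dimension $d$ and rank $r\ge2$. Put
$$m=\frac{d-r}{2},\qquad n=\frac{d+r}{2}.$$

### Known results

The general bounds of Sogge [S] and Burq–Gérard–Tzvetkov [BGT] apply to $G$. Zhang studied the scale-invariant estimates
$$\|e^{it\Delta}f\|_{L^p([0,1]\times G)}\lesssim\|f\|_{H^{\frac d2-\frac{d+2}p}},\tag{A}$$
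$$\|f\|_p\lesssim N^{\frac{d-2}2-\frac dp}\|f\|_2\qquad(-\Delta f=N^2f).\tag{B}$$
Improving [Z1, Z2], he obtained in [Z3] the best ranges known to us:

- (A) for $p>2+\frac{4(d+r)}{dr}$;
- (B) for $r\ge5$ and $p>\frac{2dr}{dr-2d-2r}$;
- (B) with a loss $N^\varepsilon$ for $r\ge4$ and $p>\frac{2d(r+1)}{dr-d-2r}$.

The optimal Strichartz bound is posed as an open question in [Z3], and sharp eigenfunction bounds for all $p$ are recorded as open in [Z4]. Sharp bounds were known for *joint* eigenfunctions of all invariant differential operators with regular spectral parameter (Marshall [M]; see also [HHH]).

### New results

**Theorem 1.** If $-\Delta f=N^2f$ with $N\ge1$, then for $2\le p\le\infty$ and $\varepsilon>0$,
$$\|f\|_p\lesssim_\varepsilon N^\varepsilon\|f\|_2\cdot\begin{cases}N^{\frac{d-r}2(\frac12-\frac1p)},&p\le\frac{2n}{n-2},\\[2pt] N^{\frac{d-2}2-\frac dp},&p\ge\frac{2n}{n-2}.\end{cases}$$
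The exponent is optimal for every $p$. If $r\ge5$ and $p>\frac{2n}{n-2}$, the factor $N^\varepsilon$ can be omitted.

**Theorem 2.** Estimate (A) holds for $2+\frac8{d+r}<p<\infty$ and fails for $2\le p<2+\frac8{d+r}$. For $2\le p\le2+\frac8{d+r}$ and $\varepsilon>0$,
$$\|e^{it\Delta}f\|_{L^p([0,1]\times G)}\lesssim_\varepsilon\|f\|_{H^{\frac{d-r}2(\frac12-\frac1p)+\varepsilon}}.$$
Apart from $\varepsilon$, the Sobolev exponent is optimal for every $p$.

For example, the range in (A) improves from $p>9/2$ to $p>14/5$ on $SU(3)$, and from $p>78/31$ to $p>65/32$ on $E_8$. Theorem 1 is the analogue for $G$ of Bourgain's discrete restriction conjecture for tori [B1], which to our knowledge is open in every dimension at least three.

The next theorem proves Conjectures 1.5 and 1.8 of [Z3] for simple groups. There they were derived from open conjectures on tori, and the second was proved in rank two.

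**Theorem 3.** For class functions, (A) holds for $2+\frac4d<p<\infty$, and (B) holds for $p>\frac{2d}{d-2}$, with a loss $N^\varepsilon$ in (B) if $r\le4$.

We do not determine whether the remaining $\varepsilon$-losses can be removed.

### Method

We view a spectral projector as a kernel on the maximal torus and cut that kernel according to the distances to the root hyperplanes. A related decomposition of the Abel transform appears in [HHH]. A piece near the hyperplanes has small $L^2$ norm, by a lattice point count.

The main new step is Proposition 7, which transfers the Bourgain–Demeter estimates [BD] from the torus to each piece. It is a wave packet refinement of Coifman–Weiss transference [CW]. As in Kakeya-type arguments, it uses that two points in general position lie on only one maximal flat.

Theorem 1 also needs a count of lattice points in caps. We obtain it by slicing, as in [BR, ZZ]. The removal of $\varepsilon$ follows ideas of [B2, KV].

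## 2. Reduction to the maximal torus

### Notation

For the upper bounds we may assume that $G$ is simply connected. Compact groups carry probability Haar measure. Let $T$ be a maximal torus, written additively as a quotient of its Lie algebra $\mathfrak t\subset\mathfrak g$. Its characters are $e^{i\langle\nu,H\rangle}$ with $\nu$ in the weight lattice $\Lambda\subset\mathfrak t$. Rescale the metric so that $\langle\Lambda,\Lambda\rangle\subset\mathbb Z$.

The letter $\alpha$ runs over the $m$ positive roots, $\rho$ is their half-sum, and $W$ is the Weyl group. Put
$$\varpi(\nu)=\prod_\alpha\frac{\langle\alpha,\nu\rangle}{\langle\alpha,\rho\rangle},\qquad\delta(H)=\prod_\alpha2i\sin\frac{\langle\alpha,H\rangle}2 .$$
The irreducible characters are $\chi_\mu=\delta^{-1}\sum_w\det(w)e^{i\langle w\mu,\cdot\rangle}$, where $\mu$ lies in the set $\Lambda^+$ of strictly dominant weights. Convolution with $\varpi(\mu)\chi_\mu$ is a projection $P_\mu$, and $-\Delta=|\mu|^2-|\rho|^2$ on its range.

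For a function $a$ on $\Lambda$ let
$$\operatorname{Op}(a)=\sum_{\mu\in\Lambda^+}\sum_{w\in W}a(w\mu)P_\mu .$$
Its convolution kernel is the class function
$$\exp Z\longmapsto\sum_{w\in W}\frac1{\delta(wZ)}\sum_{\nu\in\Lambda}\varpi(\nu)a(\nu)e^{i\langle\nu,wZ\rangle}.\tag{1}$$
Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. A function $a$ on $\mathbb Z\times\Lambda$ defines an operator on $\mathbb T\times G$, acting as $\operatorname{Op}(a(j,\cdot))$ at time frequency $j$.

In §§2–4, $N$ is a large power of $2$. We write $A\lessapprox B$ if $A\lesssim_\varepsilon N^\varepsilon B$ for all $\varepsilon>0$. A quantity is *negligible* if it is $O_M(N^{-M})$ for all $M$.

**Lemma 4.** If $P$ is a trigonometric polynomial on $T$ with frequencies $O(R)$, where $R\ge1$, then for every $M$,
$$|P(Z)|\prod_\alpha\big(|1-e^{i\langle\alpha,Z\rangle}|+R^{-1}\big)\lesssim_M\int_T\frac{R^r\,|(\delta P)(Z+Z')|}{(1+R|Z'|)^M}\,dZ'.$$

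*Proof.* By Bernstein's inequality, any polynomial $P_0$ with frequencies $O(R)$ satisfies $|P_0|\ge\frac12\|P_0\|_\infty$ on some ball of radius $c/R$. Hence
$$\|P_0\|_\infty\lesssim R\,\|(1-e^{i\langle\alpha,\cdot\rangle})P_0\|_\infty,\qquad\|P_0\|_\infty\lesssim R^r\|P_0\|_1 .$$
Choose a polynomial $J$ with frequencies $O(R)$, with $J(0)=1$ and $|J(Z')|\lesssim(1+R|Z'|)^{-M}$. Multiply $P$ by $J(\cdot-Z)$ and by those factors $1-e^{i\langle\alpha,\cdot\rangle}$ whose modulus at $Z$ exceeds $1/R$. Apply the first inequality for each remaining root, and then the second. ∎

**Lemma 5.** A two-dimensional affine plane contains $\lessapprox1$ points of $\Lambda$ of any given length at most $N$.

*Proof.* If it contains three such points, it is parallel to two orthogonal nonzero vectors $a,b\in\Lambda$ of length $N^{O(1)}$. The integers $\langle\nu,a\rangle$ and $\langle\nu,b\rangle$ determine $\nu$, and $|b|^2\langle\nu,a\rangle^2+|a|^2\langle\nu,b\rangle^2$ is constant. Now use the divisor bound for the number of solutions of $X^2+DY^2=M$, which is uniform in $D\ge1$. ∎

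### The decomposition

For $S\subset\{\nu\in\Lambda:|\nu|\le N\}$ put
$$k_S(t,H)=\sum_{\nu\in S}e^{i\langle\nu,H\rangle-it|\nu|^2}.$$
Call $F(t,x)=\sum_{\mu\in S\cap\Lambda^+}e^{-it|\mu|^2}P_\mu f(x)$ an *$S$-wave*. The operator $\operatorname{Op}(\widehat{k_S})$ dominates the orthogonal projection onto $S$-waves. Therefore
$$\|F\|_p^2\le\|\operatorname{Op}(\widehat{k_S})\|_{p'\to p}\|F\|_2^2.\tag{2}$$
Let $C_q(S)$ be the best constant in
$$\Big\|\sum_{\nu\in S}c_\nu e^{i\langle\nu,H\rangle-it|\nu|^2}\Big\|^2_{L^q(\mathbb T\times T)}\le C_q(S)\sum|c_\nu|^2 .$$
Clearly $C_\infty(S)=|S|$. Decoupling for paraboloids and ellipsoids [BD, Theorems 1.1 and 2.2] gives
$$C_{2(r+2)/r}(S)\lessapprox1,\qquad C_{2(r+1)/(r-1)}(S)\lessapprox1\ \text{ if $|\nu|$ is constant on $S$}.\tag{3}$$

Take a partition of unity on $\mathbb T$ by smooth even nonnegative functions $\omega^{(\tau)}$, with $\tau\in\{1/N,2/N,4/N,\dots,1\}$. We require that the $j$-th derivative of $\omega^{(\tau)}$ be $O(\tau^{-j})$, and that $\omega^{(\tau)}$ be supported where $\tau/2\le|1-e^{i\theta}|\le2\tau$. The lower bound is omitted for $\tau=1/N$.

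For a tuple $s=(s_\alpha)$ of such scales put
$$\omega_s(H)=\prod_\alpha\omega^{(s_\alpha)}(\langle\alpha,H\rangle),\qquad A_{S,s}=\operatorname{Op}(\widehat{k_S\omega_s}).$$
Then $\operatorname{Op}(\widehat{k_S})=\sum_sA_{S,s}$, and the sum has $\lessapprox1$ terms.

Choose positive roots $\beta_1,\dots,\beta_r$ successively, with $\beta_j$ minimizing $s_\alpha$ among the roots outside the span of $\beta_1,\dots,\beta_{j-1}$. Put $s_j=s_{\beta_j}$, so that $s_1\le\dots\le s_r$, and
$$\Pi=\prod_\alpha s_\alpha,\qquad V=\frac{s_1\cdots s_r}{s_1^r}\ge1 .$$

Let $m_j$ be the largest number of positive roots in a $j$-dimensional subspace. Thus $m_1=1$ and $m_r=m$. By the classification, $m\ge r(r+1)/2$. Inequalities like the first one below go back to Stanton–Tomas; see [Z3, §5].

**Lemma 6.** We have $m_j\le jm/r$, and hence $m-m_j\ge(r-j)(r+1)/2$. Also $m-m_j\ge r$ for $j<r$. If real numbers $a_j$ satisfy $a_1+\dots+a_j\ge m_j$ for all $j$, then $\prod_js_j^{a_j}\le\Pi$.

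*Proof.* By Schur's lemma, the orthogonal projections onto the lines $\mathbb R\alpha$ sum to $(m/r)\mathrm{Id}$. Taking the trace over a $j$-dimensional subspace gives the first claim.

Let $U$ be a proper subspace and $U'$ the span of the roots outside $U$. If a root $\alpha\in U$ is not orthogonal to some root $\beta\notin U$, then the reflection of $\beta$ in $\alpha^\perp$ lies outside $U$, so $\alpha\in U'$. Thus every root lies in $U'$ or is orthogonal to it. Irreducibility gives $U'=\mathfrak t$, which proves the second claim.

Finally, put $s_{r+1}=1$. The roots with $s_\alpha<s_{j+1}$ lie in the span of $\beta_1,\dots,\beta_j$. Hence
$$-\log\Pi\le\sum_jm_j\log\frac{s_{j+1}}{s_j}\le\sum_j(a_1+\dots+a_j)\log\frac{s_{j+1}}{s_j}=-\sum_ja_j\log s_j.\qquad∎$$

Define
$$E=E(S,s)=\sup_{j\in\mathbb Z,\ \nu'\in\Lambda}\ \sum_{\nu\in S,\ |\nu|^2=j}|\widehat{\omega_s}(\nu'-\nu)|,$$
so that $\|A_{S,s}\|_{2\to2}\lesssim E$.

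The sequence $\widehat{\omega_s}$ is a convolution of sequences supported on the lines $\mathbb Z\alpha$, of size $O(s_\alpha(1+s_\alpha|l|)^{-M})$ at $l\alpha$. Each has bounded $\ell^1$ norm. Hence $\|\widehat{\omega_s}\|_{\ell^1}\lesssim1$. Moreover, for $i\le r$ and $\mathcal B_i=\{\sum_{l\le i}x_l\beta_l:|x_l|\le1/s_l\}$,
$$E\lesssim s_1\cdots s_i\,\sup_{j,\nu'}\#\{\nu\in S\cap(\nu'+\mathcal B_i):|\nu|^2=j\}.\tag{4}$$
Lemmas 5 and 6 therefore give
$$E\lessapprox s_1s_2,\qquad E^{m/2}\lessapprox\Pi.\tag{5}$$

**Proposition 7 (transference).** For $2\le q\le\infty$ and $\gamma=1-2/q$,
$$\|A_{S,s}\|_{q'\to q}\lessapprox(N^m/\Pi)^{\gamma}\,V^{(1-\gamma)/2}\,C_q(S).$$

Write $\bar p=p/(p-2)$ and $\bar\infty=1$. Interpolating the proposition with the $L^2$ bound gives, for $2<p\le q$,
$$\|A_{S,s}\|_{p'\to p}^{\bar p}\lessapprox\frac{N^m}\Pi\,E^{\bar p-\bar q}\,V^{(\bar q-1)/2}\,C_q(S)^{\bar q}.\tag{6}$$

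## 3. Proof of Proposition 7

Fix a small $\epsilon>0$ and put
$$L=N^\epsilon,\qquad\sigma=s_1L^{-2},\qquad\lambda=L^4(N/s_1)^{1/2}.$$
Then
$$\lambda\le NL^4,\qquad\lambda\sigma\ge L^2,\qquad\lambda^2\sigma=NL^6.\tag{7}$$
In this section $\lessapprox$ allows a factor $C_\epsilon L^C$, with $C$ depending only on $G$. We write $u\xi$ for $\operatorname{Ad}(u)\xi$.

### Step 1. Frequency sectors

Take a smooth dyadic partition of unity on $\mathbb R$ with pieces supported in $[-2\lambda,2\lambda]$ and in $\pm[2^{j-1}\lambda,2^{j+1}\lambda]$, $j\ge1$. These pieces have *size* $\lambda$ and $2^j\lambda$ respectively. Enlarge each to a bump with values in $[0,1]$, equal to $1$ within $\lambda/4$ of the original support, and supported in $[-4\lambda,4\lambda]$ or $\pm[2^{j-2}\lambda,2^{j+2}\lambda]$.

Choose one piece for each $\alpha$, evaluate it at $\langle\alpha,\nu\rangle$, and multiply. This gives a partition of unity on $\mathfrak t$ by functions $\phi_0$, with enlargements $\phi$. Only $\lessapprox1$ of the $\phi_0$ have support meeting $\{|\nu|\le NL\}$. The others contribute a negligible kernel to $A_{S,s}$. So we fix one of the former and estimate $\operatorname{Op}(\widehat{k_S\omega_s}\,\phi_0)$.

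Let $\lambda_\alpha$ be the size of the factor attached to $\alpha$, and put
$$\mathcal F=\operatorname{supp}\phi,\qquad D=\prod_\alpha\lambda_\alpha,\qquad\vartheta=\lambda^{2m}/D^2 .$$
On $\mathcal F$ we have $|\nu|\lesssim NL^4$. Each factor of $\phi$ is the Fourier transform of a measure of mass $O(1)$. After multiplication by $\langle\alpha,\nu\rangle$ the mass is $O(\lambda_\alpha)$. Hence $\|\check\phi\|_{L^1(\mathfrak t)}\lesssim1$, and $\Phi(Z)=\sum_\nu\varpi(\nu)\phi(\nu)e^{i\langle\nu,Z\rangle}$ satisfies
$$\|\Phi\|_{L^1(T)}\lesssim D,\qquad\Phi(Z)\text{ is negligible for }|Z|\ge L/\lambda.\tag{8}$$

Fix an open Weyl chamber meeting $\mathcal F$, and let $e_1,\dots,e_r$ be dual to its simple roots. For $\nu=\sum c_ie_i\in\mathcal F$ put $\tilde\nu=\sum(|c_i|+\lambda)e_i$. A coordinate $c_i$ can be negative only if $|c_i|\le4\lambda$, so $|\tilde\nu-\nu|\lesssim\lambda$. Also $|\langle\alpha,\tilde\nu\rangle|\asymp\lambda_\alpha$ for all $\alpha$. Fix one such vector $\nu_*=\tilde\nu$, and put $\|u\|=|u\nu_*-\nu_*|/\lambda$ for $u\in G$.

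We use the standard inequality $\langle u\xi,\xi'\rangle\le\langle\xi,\xi'\rangle$, or equivalently $|\xi-\xi'|\le|u\xi-\xi'|$, for $\xi,\xi'$ in one closed chamber. It shows that the vectors $ue_i-e_i$ have nonnegative mutual inner products. So for $\nu,\nu'\in\mathcal F$ we have $\lambda\|u\|\asymp|u\tilde\nu-\tilde\nu|\le2|u\tilde\nu-\tilde\nu'|$. Therefore
$$1+\|u\|\lesssim1+\operatorname{dist}(u\nu,\mathcal F)/\lambda\qquad(\nu\in\mathcal F).\tag{9}$$

Harish-Chandra's formula [HC] states that
$$\int_Ge^{\langle u\xi,\xi\rangle}du=c\,\varpi(\xi)^{-2}\sum_w\det(w)e^{\langle w\xi,\xi\rangle}.$$
With $\xi=\nu_*/(R\lambda)$ it gives $\int e^{-\|u\|^2/2R^2}du\lesssim R^{2m}\vartheta$. Furthermore, if $\operatorname{dist}(u\nu_*,\mathfrak t)\le R\lambda$, the chamber inequality gives $|u\nu_*-w\nu_*|\le2R\lambda$ for some $w\in W$. Thus for $R\ge1$ and every Cartan subalgebra $\mathfrak t'$,
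$$|\{u:\|u\|\le R\}|+|\{u:\operatorname{dist}(u\nu_*,\mathfrak t')\le R\lambda\}|\lesssim R^{2m}\vartheta.\tag{10}$$

### Step 2. Sector operators

On $\mathfrak g$ write $\hat\zeta(\xi)=\int\zeta(Y)e^{i\langle\xi,Y\rangle}dY$. Fix $\zeta\in C_c^\infty(\mathfrak g)$ with $\hat\zeta\ge0$ and $\hat\zeta(0)>0$. Define
$$\psi(Y)=\lambda^{2m}\zeta(\lambda Y)\int_{\mathfrak t}\phi(\nu)e^{-i\langle\nu,Y\rangle}d\nu,\qquad Q_uf(x)=\int_{\mathfrak g}f(x\exp(uY))\psi(Y)\,dY.$$
Then $\|\psi\|_1\lesssim1$. If $A$ is bounded in every $C^k$ norm near $\operatorname{supp}\zeta$, then
$$\int\psi(Y)A(\lambda Y)e^{i\langle\xi,Y\rangle}dY=\lambda^{-r}\int_{\mathfrak t}\phi(\nu)\,\widehat{\zeta A}\Big(\frac{\xi-\nu}\lambda\Big)d\nu=O_M\Big(\big(1+\operatorname{dist}(\xi,\mathcal F)/\lambda\big)^{-M}\Big).\tag{11}$$

Each $Q_u$ commutes with left translations and with the $P_\mu$. The operator $\int Q_u^*Q_u\,du$ is bi-invariant, so it equals $\sum b(\mu)P_\mu$ for some scalars $b(\mu)$.

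We compute $b$ by Kirillov's formula, which follows from those of Weyl and Harish-Chandra. It states that $j(Z)\chi_\mu(e^Z)=\varpi(\mu)\int e^{i\langle u\mu,Z\rangle}du$, where $j$ is analytic and $j(0)=1$. It gives
$$b(\nu)=\int_G\iint\overline{\psi(Y')}\psi(Y)\,j(Z)^{-1}e^{i\langle u\nu,Z\rangle}\,dY\,dY'\,du,\qquad Z=\log(e^{-Y'}e^Y).$$
This formula extends $b$ to a smooth $W$-invariant function on $\mathfrak t$. We claim that
$$|\nabla^kb|\lesssim_k\vartheta\lambda^{-k}\ \text{ on }\mathcal F,\qquad|b|\gtrsim\vartheta\ \text{ on }\operatorname{supp}\phi_0.\tag{12}$$

Let $\nu\in\mathcal F$. As a function of $(\lambda Y,\lambda Y')$, the vector $\lambda Z$ is bounded in every $C^k$. Since $|\nu|/\lambda^2\lesssim1/L$, the function $j(Z)^{-1}e^{i\langle u\nu,Z-Y+Y'\rangle}$ is $1+O(1/L)$ in every $C^k$. Apply (11) in $Y$, and integrate in $u$ using (9) and (10). This proves the upper bounds, and also
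$$b(\nu)=\int_G|\hat\psi(u\nu)|^2du+O(\vartheta/L).$$

If $\nu\in\operatorname{supp}\phi_0$, the identity in (11) shows that $\hat\psi(\xi)\gtrsim1$ for $|\xi-\nu|\le c\lambda$. Take $u=e^X$, where $X$ has component at most $c'$ in $\mathfrak t$ and at most $c'\lambda/\lambda_\alpha$ in the real root plane of each $\alpha$. Then $|u\nu-\nu|\le|[X,\nu]|\le c\lambda$. These $u$ form a set of measure $\gtrsim\vartheta$. This proves (12).

### Step 3. Factorization through the torus

Choose $\eta_0\in C_c^\infty(\mathfrak t)$ with $\eta_0\ge0$, $\hat\eta_0\ge0$ and $\int\eta_0=1$. Set it equal to zero on a small fixed neighbourhood of the root hyperplanes, removing mass at most $1/(2|W|)$. Dilate the result to scale $\sigma$, preserving its mass, and regard it as a function $\eta$ on $T$. Thus $0\le\eta\lesssim\sigma^{-r}$, and $|\langle\alpha,H'\rangle|\asymp\sigma$ for all $\alpha$ when $H'\in\operatorname{supp}\eta$. Put
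$$\Gamma(\nu)=b(\nu)\phi(\nu)\sum_w\phi(w\nu)\int\eta(H')e^{i\langle\nu-w\nu,H'\rangle}dH'.$$
On $\operatorname{supp}\phi_0$ the sum over $w$ has real part at least $1/2$. By (12) and (7), $|\nabla^k(\phi_0/\Gamma)|\lesssim_k\vartheta^{-1}\sigma^k$.

Define $k^\flat$ on $\mathbb T\times T$ by $\widehat{k^\flat}=\widehat{k_S\omega_s}\,\phi_0/\Gamma$. It is negligible outside the $L\sigma$-neighbourhood of $\operatorname{supp}\omega_s$.

Expand $\omega_s$ in its Fourier series. Then $\widehat{k^\flat}$ becomes an $\ell^1$-bounded combination of multipliers of size $O(\vartheta^{-1})$, each supported on a translate of $\{(-|\nu|^2,\nu):\nu\in S\}$. Hence
$$\|k^\flat*h\|_q\lesssim\vartheta^{-1}C_q(S)\|h\|_{q'}.\tag{13}$$

Let $U_H=\operatorname{Op}(\phi\,e^{i\langle\cdot,H\rangle})$. For $f$ on $\mathbb T\times G$ define
$$\mathcal Wf(u,y;t,H)=\big(Q_uU_Hf(t,\cdot)\big)(y).$$
We have the exact identity
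$$\big\langle\operatorname{Op}(\widehat{k_S\omega_s}\,\phi_0)f,g\big\rangle=\int k^\flat(t'-t,H'-H)\,\mathcal Wf(u,y;t,H)\,\eta(H')\,\overline{\mathcal Wg(u,y;t',H')},\tag{14}$$
where the integral is over all six variables. Indeed, on the component with time frequency $j$ and weight $\mu$, the right side has multiplier $\sum_w\widehat{k^\flat}(j,w\mu)\Gamma(w\mu)$.

Up to a negligible error we may restrict $H$ to the $2L\sigma$-neighbourhood $\Omega$ of $\operatorname{supp}\omega_s$. Since $L\sigma=s_1/L$, we have $|\Omega|\lesssim s_1\cdots s_r$, and on $\Omega$
$$|1-e^{i\langle\alpha,H\rangle}|+1/N\asymp s_\alpha .$$
If $s_1>1/N$, the term $1/N$ can be omitted.

Consider the bilinear map
$$B(f,g)=1_\Omega(H)\,\mathcal Wf(u,y;t,H)\cdot\eta(H')\,\mathcal Wg(u,y;t',H').$$
We claim that
$$\|B(f,g)\|_{L^1_{u,y}L^2_{t,H,t',H'}}\lessapprox\vartheta V^{1/2}\|f\|_2\|g\|_2,\tag{15}$$
$$\|B(f,g)\|_{L^1}\lessapprox\vartheta\,(N^m/\Pi)\,\|f\|_1\|g\|_1.\tag{16}$$
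Bilinear complex interpolation then bounds $B:L^{q'}\times L^{q'}\to L^1_{u,y}L^{q'}$ by $\lessapprox\vartheta(N^m/\Pi)^\gamma V^{(1-\gamma)/2}$. For fixed $(u,y)$, the $L^{q'}$ norm of $B(f,g)$ is the product of the norms of its two factors. So (13) and (14) give the proposition.

By (12), $\|\mathcal Wf\|^2_{L^2_{u,y,t}}\lesssim\vartheta\|f\|_2^2$ for each $H$. Cauchy–Schwarz therefore bounds the left side of (15) by $C\vartheta|\Omega|^{1/2}\sigma^{-r/2}\|f\|_2\|g\|_2$. This proves (15).

### Step 4. Kernel estimates

By (1), the kernel of $U_H$ is $K_H(\exp Z)=\sum_w\Phi(wZ+H)/\delta(wZ)$. Estimate (16) will follow if, uniformly in $x_0\in G$,
$$\int_G\int_G\int_\Omega\int_T|Q_uK_H(x_0y)|\,|Q_uK_{H'}(y)|\,\eta(H')\,dH'\,dH\,dy\,du\lessapprox\vartheta N^m/\Pi.\tag{17}$$

Apply Lemma 4 with $R=NL^4$, together with (8). It shows that $K_H(x)$, and hence $Q_uK_H(x)$, is negligible unless
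$$x\text{ lies within }O(\sigma/L)\text{ of the conjugacy class of }\exp(-H).\tag{18}$$
We also have $\int_T|(\delta K_H)(Z)|\,dH\lesssim D$ for each $Z$. So Lemma 4 and (18) give the first bound below. Weyl's integration formula and (8) give the second:
$$\sup_{u,x}\int_\Omega|Q_uK_H(x)|\,dH\lessapprox D/\Pi,\qquad\|K_{H'}\|_1\lesssim D\sigma^m\quad(H'\in\operatorname{supp}\eta).\tag{19}$$

For $x$ conjugate to $\exp Z$ put $\ell(x)=\min_\alpha|1-e^{i\langle\alpha,Z\rangle}|$. This is the $(r+1)$-st smallest singular value of $\operatorname{Ad}x-1$, so it is Lipschitz in $x$. If $\ell(x)>0$, then $\mathfrak t_x=\ker(\operatorname{Ad}x-1)$ is a Cartan subalgebra, and
$$\ell(x)\operatorname{dist}(\xi,\mathfrak t_x)\le|x\xi-\xi|\le\|\operatorname{Ad}x-1\|\operatorname{dist}(\xi,\mathfrak t_x).\tag{20}$$
Call such an $x$ *aligned with $u$* if $\operatorname{dist}(u\nu_*,\mathfrak t_x)\lesssim L\lambda$. The implied constant will be enlarged a bounded number of times. By (10), a given $x$ is aligned only with a set of $u$ of measure $\lessapprox\vartheta$.

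**Claim.** *If $\ell(x)\gtrsim\sigma$, then $Q_uK_H(x)$ is negligible unless $x$ is aligned with $u$.*

*Proof.* Write $x=vhv^{-1}$ with $h=\exp Z_0$, and put $\ell=\ell(x)$. The operator $\mathcal R=\ell(\operatorname{Ad}h^{-1}-1)^{-1}$ on $\mathfrak t^\perp$ has norm at most $1$. For small $(Z',X)\in\mathfrak t\oplus\mathfrak t^\perp$ consider the map
$$(Z',X)\longmapsto\ell^{-1}\log\big(h^{-1}e^{\mathcal RX}he^{\ell Z'}e^{-\mathcal RX}\big)=\ell^{-1}\log\big(e^{\mathcal RX+\ell X}e^{\ell Z'}e^{-\mathcal RX}\big).$$
The last expression is jointly smooth in $(Z',X,\mathcal R,\ell)$ for $\|\mathcal R\|\le1$ and $0\le\ell\le2$. Its differential at $(Z',X)=0$ is the identity, so the inverse function theorem applies uniformly.

Hence, for $|Y|\le c\ell$, the element $he^Y$ is conjugate to $\exp(Z_0+\ell\,\mathcal Z(Y/\ell))$. Here $\mathcal Z$ is bounded in every $C^k$, $\mathcal Z(0)=0$, and $d\mathcal Z(0)$ is the orthogonal projection onto $\mathfrak t$.

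By (7), $|\nu|/(\ell\lambda^2)\lesssim1$ on $\mathcal F$, and $\ell\lambda\gg1$. So for $|Y|\lesssim1/\lambda$,
$$K_H(x\exp(uY))=\sum_{w\in W}\sum_{\nu\in\mathcal F\cap\Lambda}c_{w,\nu}\,A_{w,\nu}(\lambda Y)\,e^{i\langle u^{-1}vw\nu,Y\rangle},$$
where $|c_{w,\nu}|\le N^{O(1)}$ and the $A_{w,\nu}$ are bounded in every $C^k$.

By (11), the integral against $\psi$ is negligible unless $\operatorname{dist}(u^{-1}vw\nu,\mathcal F)\le L\lambda$ for some $w,\nu$. In that case (9) gives $|vw\nu_*-u\nu_*|\lesssim L\lambda$, and $vw\nu_*\in\mathfrak t_x$. ∎

### Step 5. Counting sectors

Suppose that $x$ is aligned with $u$ and that $\ell(xz)\gtrsim\sigma$. Then $xz$ is aligned with $u$ in each of the following cases:

1. $z=\exp Y$ with $|Y|\lesssim1/\lambda$;
2. $z=y^{-1}$, where $y$ is aligned with $u$ and $\|\operatorname{Ad}y-1\|\lesssim\sigma$.

To see this, let $\xi$ be the projection of $u\nu_*$ onto $\mathfrak t_x$. Then $|xz\xi-\xi|=|z\xi-\xi|$. In case 1 this is $\lesssim NL^4/\lambda\le\sigma\lambda$. In case 2 it is $\lesssim\sigma L\lambda$, by (20). In both cases (20) gives $\operatorname{dist}(\xi,\mathfrak t_{xz})\lesssim L\lambda$, as required.

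Let $H'\in\operatorname{supp}\eta$. By (18) and the Claim, $Q_uK_{H'}(y)$ is negligible unless $\ell(y)\asymp\|\operatorname{Ad}y-1\|\asymp\sigma$ and $y$ is aligned with $u$. By case 1, all the points $x=y\exp(uY)$ in the integral defining $Q_uK_{H'}(y)$ are then aligned with $u$.

Since $K_{H'}$ is a class function, $\|Q_uK_{H'}\|_1$ does not depend on $u$. Averaging over $u$ and using (19), we get, up to a negligible error,
$$\|Q_uK_{H'}\|_1\lesssim\int_G|K_{H'}(x)|\,\big|\{u':x\text{ is aligned with }u'\}\big|\,dx\lessapprox\vartheta D\sigma^m.\tag{21}$$

Next, only a set of $u$ of measure $\lessapprox\vartheta$, depending on $x_0$ alone, contributes non-negligibly to (17). If $s_1=1/N$ this is trivial, because then $\lambda=NL^4$ and $\vartheta\asymp1$.

If $s_1>1/N$, then by (18) and the Claim a non-negligible contribution requires that $x=x_0y$ have $\ell(x)\gtrsim s_1$ and be aligned with $u$, with $y$ as above. Then $\ell(x_0)\ge\ell(x)-O(\sigma)\gtrsim s_1$. By case 2, $x_0=xy^{-1}$ is aligned with $u$, which gives the required bound on the measure.

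Combining this with (19) and (21), the left side of (17) is
$$\lessapprox\vartheta\cdot\frac D\Pi\cdot\vartheta D\sigma^m=\vartheta\,\frac{(\lambda^2\sigma)^m}\Pi\lessapprox\vartheta\,\frac{N^m}\Pi .$$
This proves (17) and Proposition 7. ∎

## 4. The estimates at the critical exponents

By (2) and (6), $S$-waves satisfy $\|F\|_p\lessapprox N^{m(1/2-1/p)}\|F\|_2$ provided that for each $s$ there is $q\ge p$ with
$$E^{\bar p-\bar q}\,V^{(\bar q-1)/2}\,C_q(S)^{\bar q}\lessapprox\Pi.\tag{22}$$
For each $s$ we may also split $S$ into $\lessapprox1$ subsets and check (22) for each subset, with its own $q$.

We check (22) by Lemma 6. Note that the $j$-th partial sum of the exponents of $V$ is $-(r-j)$.

### The Schrödinger equation

Let $S=\{\nu\in\Lambda:|\nu|\le N\}$, $\bar p=(n+2)/2$ and $\bar q=(r+2)/2$. By (3) and (5), the left side of (22) is $\lessapprox(s_1s_2)^{m/2}V^{r/4}$. The partial sums of the exponents are
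$$\frac m2-\frac{r(r-1)}4\ge\frac r2\ge m_1,\qquad m-\frac{r(r-j)}4\ge m_j\quad(j\ge2).$$
Thus (22) holds at $p=2(n+2)/n$.

### Eigenfunctions

Let $S$ be the set of weights of a fixed length in $(N/2,N]$, and let $\bar p=n/2$. If $r=2$, take $q=\infty$. Then (22) follows from (5) and Lemma 5.

Now let $r\ge3$ and fix $s$. For dyadic $h$ with $1/N\le h\lesssim1$ put
$$S_h=\{\nu\in S:hN\le1+|\langle\nu,\beta_1\rangle|<2hN\}.$$
Fix $\langle\nu,\beta_j\rangle$ for $j\le r-2$ and apply Lemma 5. This gives $|S_h|\lessapprox hN^{r-2}$.

**Lemma 8.** Put $v=(Ns_1)^{-1}\min(1/h,\,s_r/s_1)$. Then $E=E(S_h,s)$ satisfies at least one of
$$\text{(i)}\quad E\lessapprox s_1s_2s_r,\qquad\qquad\text{(ii)}\quad E\lessapprox v^{1/3}(s_1s_2s_3)^{2/3}.$$

*Proof.* We use (4) with $i=r$. Let $\nu_0$ and $\nu_0+y$ be points of $S_h$ in one translate of $\mathcal B_r$. Then $2\langle\nu_0,y\rangle=-|y|^2$, so $y$ lies in the symmetric convex body
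$$\mathcal C=\{y\in2\mathcal B_r:|\langle\nu_0,y\rangle|\le Cs_1^{-2}\}.$$
Since $|\nu_0|\asymp N$ and $1/s_1\le N/s_r$, we have
$$\max_j|\langle\nu_0,\beta_j\rangle|/s_j\gtrsim\max(hN/s_1,\,N/s_r).$$
Hence $\operatorname{vol}\mathcal C\lesssim v/(s_1\cdots s_r)$.

Let $l_1\le\dots\le l_r$ be the successive minima of $\Lambda$ for the norm $\xi\mapsto\sup_{y\in\mathcal C}|\langle\xi,y\rangle|$, attained at independent vectors $\xi_i$. The unit ball of this norm has volume $\asymp1/\operatorname{vol}\mathcal C$. So Minkowski's second theorem gives $l_1\cdots l_r\lesssim v/(s_1\cdots s_r)$. Fixed multiples of the basis dual to $(\beta_j)$ lie in $\Lambda$, so also $l_i\lesssim1/s_{r+1-i}$.

Fixing the integers $\langle\xi_i,y\rangle$ for $i\le r-2$ confines $y$ to a plane. By Lemma 5, the number of points is $\lessapprox\prod_{i\le r-2}(1+l_i)$.

If $l_1\le1$, this product is $\lesssim(s_3\cdots s_{r-1})^{-1}$, and (4) gives (i). Otherwise it is
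$$\lesssim l_1\cdots l_{r-2}\le(l_1\cdots l_{r-3})^{2/3}(l_1\cdots l_r)^{1/3}\lesssim(s_4\cdots s_r)^{-2/3}\Big(\frac v{s_1\cdots s_r}\Big)^{1/3},$$
and (4) gives (ii). ∎

*Case (i).* Take $\bar q=(r+1)/2$. By (3), the left side of (22) is $\lessapprox(s_1s_2s_r)^{(m-1)/2}V^{(r-1)/4}$. The partial sums of the exponents are:

- for $j=1$: $\ \frac{m-1}2-\frac{(r-1)^2}4\ge\frac{3(r-1)}4\ge1$;
- for $2\le j<r$: $\ m-1-\frac{(r-j)(r-1)}4\ge m-\frac{(r-j)(r+1)}2\ge m_j$;
- for $j=r$: $\ \frac{3(m-1)}2\ge m$.

*Case (ii).* Take $q=\infty$ and put $a=(m-5r+10)/2$. Then $a\ge(r-4)(r-5)/4\ge0$ and $\bar p-1=a+3(r-2)$. Use (5) for $E^a$ and (ii) for $E^{3(r-2)}$. Since $v^{r-2}\le(Ns_1)^{2-r}h^{-1}(s_r/s_1)^{r-3}$, we get
$$E^{\bar p-1}|S_h|\lessapprox s_1^{a+1}\,s_2^{a+2r-4}\,s_3^{2r-4}\,s_r^{r-3}.$$
The partial sums of the exponents are:

- for $j=1$: $\ a+1\ge1$;
- for $j=2$: $\ m-3r+7\ge m-\frac{(r-2)(r+1)}2\ge m_2$, because $(r-3)(r-4)\ge0$;
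- for $3\le j<r$: $\ m-r+3\ge m_j$;
- for $j=r$: $\ m$.

In both cases (22) holds at $p=2n/(n-2)$.

Cauchy–Schwarz gives $\|F\|_\infty\lesssim N^m|S|^{1/2}\|F\|_2$. This factor is $O(N^{d/2})$ for the ball and $\lessapprox N^{(d-2)/2}$ for the sphere. Interpolating between $2$, the critical exponent and $\infty$ proves the upper bounds of Theorems 1 and 2 with an $\varepsilon$-loss.

### Class functions

Let $S$ be the ball or the sphere above. Let $F$ be an $S$-wave that is a class function, with $\|F\|_2=1$. Then $\delta F$ is an exponential sum on $\mathbb T\times T$ of the form defining $C_q(S)$, with $L^2$ norm $O(1)$. Weyl's integration formula, Lemma 4 and Minkowski's inequality give
$$\|F\|_p^p\lesssim\sum_s\Pi^{2-p}\sup_{F'}\int\omega_s|F'|^p,$$
where $F'$ runs over the translates of $\delta F$.

Schur's test gives $\int\omega_s|F'|^2\lesssim E$. By Hölder's inequality, the term indexed by $s$, raised to the power $2\bar p/p$, is therefore
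$$\lesssim\Pi^{-2}E^{\bar p-\bar q}C_q(S)^{\bar q}.$$
For the sphere in rank $r\ge3$, we first split $F'$ according to the sets $S_h$.

Now increase the values of $\bar p$ used above by $m/2$, keeping the same $q$. By (22) and (5), the last display is $\lessapprox1$. Thus $\|F\|_p\lessapprox1$ at $p=2(d+2)/d$ for the ball, and at $p=2d/(d-2)$ for the sphere. Interpolation with $L^\infty$ proves Theorem 3 with an $\varepsilon$-loss.

**Remark.** For $S=\{\mu\}$, (4) and Lemma 6 give $E^{m/r}\lesssim\Pi$. So (22) holds with $q=\infty$ and $p=2(d+r)/(d-r)$. This gives Marshall's joint eigenfunction bounds on $G$, up to $N^\varepsilon$, with no regularity assumption on $\mu$.

## 5. Removing the loss above the critical exponents

Fix $p<\infty$ above the relevant critical exponent, and put $\gamma=1-2/p$. In this section $q$ denotes a denominator, and $N$ need not be a power of $2$. Take $0\le\varphi\in C_c^\infty(\mathbb R)$ with $\varphi=1$ on $[0,1]$, and let
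$$K(t)=\varphi(-\Delta/N^2)\,e^{it(\Delta-|\rho|^2)}.$$

We use two known bounds. First, if $t=2\pi(a/q+\tau)$ with $(a,q)=1$, $q\le N$ and $|\tau|\le1/(qN)$, then
$$\|K(t)\|_{1\to\infty}\lesssim N^dq^{-r/2}(1+N^2|\tau|)^{-r/2}.\tag{23}$$
This is the kernel bound of [Z1]. It also follows from (1), Lemma 4 and Weyl's inequality for smooth quadratic sums. Second, the dispersive estimate [BGT, Lemma 2.5] and interpolation give
$$\|K(2\pi\tau)\|_{p'\to p}\lesssim(|\tau|+N^{-2})^{-d\gamma/2}\qquad(|\tau|\le c/N).\tag{24}$$

### Splitting the propagator

Let $\kappa>0$ be small, depending on $p$ and $G$. Suppose $q\le N^\kappa$ and $|\tau|\le2N^{\kappa-2}$. Finite Fourier inversion and the Gauss sum bound give
$$e^{-2\pi ia|\nu|^2/q}=\sum_{z\in T,\ qz=0}g(a/q,z)\,e^{i\langle\nu,z\rangle},\qquad|g(a/q,z)|\lesssim q^{-r/2}.$$
Correspondingly, $K(t)$ is a sum over $z$ of operators of the form $\operatorname{Op}(\cdot)$.

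Suppose $z$ is not central. Then $|1-e^{i\langle\alpha,z\rangle}|\gtrsim1/q$ for some $\alpha$. By (1) and Poisson summation, $\delta$ times the kernel of this term is $O(N^{m+r})$, and is negligible outside the $N^{2\kappa-1}$-neighbourhood of $-Wz$. By Lemma 4 the kernel is $O(qN^{d-1})$.

Suppose $z$ is central. Then the term is $g(a/q,z)R_zK(2\pi\tau)$, where $R_z=\sum e^{i\langle\mu,z\rangle}P_\mu$ is a unimodular multiple of a translation.

Let $0\le\zeta\le1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. On each of the disjoint arcs above define
$$K_1(t)=\zeta(N^{2-\kappa}\tau)\sum_{z\text{ central},\ qz=0}g(a/q,z)R_zK(2\pi\tau).$$
Set $K_1=0$ elsewhere, and put $K_2=K-K_1$. Dirichlet's theorem, (23) and the bound for noncentral $z$ give some $c>0$ such that
$$\sup_t\|K_2(t)\|_{1\to\infty}\lesssim N^{d-c},\qquad\int_{\mathbb T}\|K_2(t)\|_{1\to\infty}dt\lesssim N^{d-2-c}\quad\text{if }r\ge5.\tag{25}$$
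The second bound uses $\sum_{q>N^\kappa}q^{1-r/2}\lesssim N^{-\kappa/2}$.

### The main term for the Schrödinger equation

We show that, for $p>2+4/d$, convolution in time with $K_1$ has norm $O(N^{d-2(d+2)/p})$ from $L^{p'}(\mathbb T\times G)$ to $L^p(\mathbb T\times G)$.

For dyadic $Q\le N^\kappa$ and dyadic $\tau$ with $N^{-2}\le\tau\lesssim N^{\kappa-2}$, let $\mathcal M_{Q,\tau}$ be the set of $t$ with $|t/2\pi-a/q|\le\tau$ for some $a$ and some $q\in[Q,2Q)$. Its indicator is at most
$$\sum_{Q\le q<2Q}\ \sum_{a\in\mathbb Z}\zeta\Big(\frac{t/2\pi-a/q}\tau\Big).$$
The $j$-th Fourier coefficient of this majorant is $O(\tau Q\,d_Q(j)(1+\tau|j|)^{-2})$, where $d_Q(j)=\#\{q<2Q:q\mid j\}$.

Fix an integer $B>1/\gamma$, and take $\kappa$ so small that $(2Q)^B\le1/\tau$. On any interval of length $1/\tau$,
$$\sum_jd_Q(j)^B\lesssim\tau^{-1}\sum_{q_1,\dots,q_B<2Q}\frac1{\operatorname{lcm}(q_1,\dots,q_B)}\lesssim_\varepsilon\tau^{-1}Q^\varepsilon .$$
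So the Fourier coefficients have $\ell^B$ norm $O(\tau^{1-1/B}Q^{1+\varepsilon})$. By Hausdorff–Young and positivity, this bounds convolution with $1_{\mathcal M_{Q,\tau}}$ from $L^{p_1'}$ to $L^{p_1}$, where $1-2/p_1=1/B$.

Interpolating with the trivial $L^1\to L^\infty$ bound, the $L^{p'}\to L^p$ norm is $O(\tau^{1-\gamma}Q^{1-c'})$ for some $c'>0$. By (24), the norm of convolution with $K_1$ is therefore
$$\lesssim\sum_{Q,\tau}Q^{1-c'-r/2}\,\tau^{1-(d+2)\gamma/2}\lesssim N^{d-2(d+2)/p}.$$

### The main term for eigenfunctions

Let $r\ge5$ and let $N^2$ be an eigenvalue. The projection onto its eigenspace is $\int_{\mathbb T}K(t)e^{it(N^2+|\rho|^2)}dt$.

Since $\sum q^{1-r/2}<\infty$, the contribution of $K_1$ is a bounded combination of operators $R_zh(\sqrt{-\Delta})$. Here $h$ is supported in $[0,CN]$ and
$$|h(\xi)|\lesssim N^{\kappa-2}(1+N^{\kappa-1}|\xi-N|)^{-2}.$$
For $p\ge2(d+1)/(d-1)$, Sogge's theorem [S] says that the projection onto a unit spectral interval in $[0,CN]$ has $L^{p'}\to L^p$ norm $O(N^{d-1-2d/p})$. Our $p$ lies in this range. Summing over unit intervals, the contribution of $K_1$ has norm $O(N^{d-2-2d/p})$.

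This argument also applies for $p=\infty$, where together with (25) it already proves (B).

### Conclusion

In the Schrödinger case put $\beta=d$ and let $\mathcal K$ be convolution in time with $K$. In the eigenfunction case put $\beta=d-2$ and let $\mathcal K$ be the projection. Let $e_p=\beta/2-(\beta+2)/p$, which is the exponent in (A) or (B).

In both cases $\mathcal K$ is positive, and we have shown that $\mathcal K=\mathcal K_1+\mathcal K_2$ with
$$\|\mathcal K_1\|_{p'\to p}\lesssim N^{2e_p},\qquad\|\mathcal K_2\|_{1\to\infty}\lesssim N^{\beta-c}.$$

Let $F$ be a wave of frequency at most $N$, or the eigenfunction, with $\|F\|_2=1$. Then $\mathcal KF=F$. Put
$$\Theta=C_0N^{(\beta-c)/2},\qquad X=\int_{|F|>\Theta}|F|^p,\qquad g=|F|^{p-2}F\,1_{|F|>\Theta}.$$
Then
$$X^2=|\langle F,g\rangle|^2\le\langle\mathcal Kg,g\rangle\lesssim N^{2e_p}X^{2/p'}+N^{\beta-c}\Theta^{-2}X^2 .$$
For large $C_0$ the last term is absorbed, so $X\lesssim N^{pe_p}$.

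Let $p_0<p$ be the relevant critical exponent. Section 4 gives $\|F\|_{p_0}\lessapprox N^{e_{p_0}}$. Hence
$$\int_{|F|\le\Theta}|F|^p\lessapprox\Theta^{p-p_0}N^{p_0e_{p_0}}\lesssim N^{pe_p-c(p-p_0)/2}.$$
Thus $\|F\|_p\lesssim N^{e_p}$. For (A), sum over dyadic $N$ by the Littlewood–Paley inequality [BGT, Corollary 2.3]. This proves all the upper bounds in Theorems 1–3.

## 6. Optimality

The examples are standard; compare [M, Z3].

Let $h$ be the diagonal matrix coefficient of a unit highest weight vector of weight $2\rho$. It is defined on the adjoint group, and $|h|\le1$. The power $h^k$ is the corresponding coefficient for the highest weight $2k\rho$. It is therefore an eigenfunction with $N\asymp k$, and $\int|h|^{2k}=(2k+1)^{-m}$. By monotonicity in the exponent, $\int|h|^{pk}\gtrsim_pk^{-m}$. Hence
$$\|h^k\|_p\gtrsim N^{m(1/2-1/p)}\|h^k\|_2 .$$
This proves optimality in Theorems 1 and 2 up to the critical exponents. It also shows that (A) fails for $p<2+8/(d+r)$.

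For larger $p$ we use Bernstein's inequality $\|f\|_p\gtrsim N^{-d/p}\|f\|_\infty$, valid at frequencies $O(N)$.

By Weyl's law, the $O(N^2)$ distinct eigenvalues in $[N^2/4,N^2]$ have total multiplicity $\gtrsim N^d$. So one of them has multiplicity $\gtrsim N^{d-2}$. Its reproducing kernel $f$ satisfies $\|f\|_\infty\gtrsim N^{(d-2)/2}\|f\|_2$, and therefore saturates (B).

Finally, let $f$ be the reproducing kernel for all eigenvalues up to $N^2$. Then $\|e^{it\Delta}f\|_\infty\gtrsim N^{d/2}\|f\|_2$ for $|t|\le N^{-2}$, so $f$ saturates (A). This completes the proof of Theorems 1–3. ∎

## References

- [B1] J. Bourgain, *Eigenfunction bounds for the Laplacian on the n-torus*, Int. Math. Res. Not. (1993).
- [B2] J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I*, Geom. Funct. Anal. 3 (1993).
- [BD] J. Bourgain, C. Demeter, *The proof of the $l^2$ decoupling conjecture*, Ann. of Math. 182 (2015).
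- [BR] J. Bourgain, Z. Rudnick, *Restriction of toral eigenfunctions to hypersurfaces and nodal sets*, Geom. Funct. Anal. 22 (2012).
- [BGT] N. Burq, P. Gérard, N. Tzvetkov, *Strichartz inequalities and the nonlinear Schrödinger equation on compact manifolds*, Amer. J. Math. 126 (2004).
- [CW] R. Coifman, G. Weiss, *Transference Methods in Analysis*, CBMS Regional Conference Series 31, AMS.
- [HC] Harish-Chandra, *Differential operators on a semisimple Lie algebra*, Amer. J. Math. 79 (1957).
- [HHH] P. Harris, J. Hou, X. Huang, *Higher rank spectral projector estimates and a Stein–Tomas restriction theorem*, arXiv:2610.29721.
- [KV] R. Killip, M. Vişan, *Scale invariant Strichartz estimates on tori and applications*, Math. Res. Lett. 23 (2016).
- [M] S. Marshall, *$L^p$ norms of higher rank eigenfunctions and bounds for spherical functions*, J. Eur. Math. Soc. 18 (2016).
- [S] C. Sogge, *Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds*, J. Funct. Anal. 77 (1988).
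- [Z1] Y. Zhang, *Strichartz estimates for the Schrödinger flow on compact Lie groups*, Anal. PDE 13 (2020).
- [Z2] Y. Zhang, *Schrödinger equations on compact globally symmetric spaces*, arXiv:2005.00429.
- [Z3] Y. Zhang, *On Fourier restriction type problems on compact Lie groups*, arXiv:2005.11451.
- [Z4] Y. Zhang, *Restriction of eigenfunctions on products of spheres to submanifolds of maximal flats*, arXiv:2511.14615.
- [ZZ] C. Zhang, Z. Zhu, *Restriction estimates for toral eigenfunctions and lattice points in spherical regions*, arXiv:2606.08650.
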